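\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\sI}{\mathsf I}
\newcommand{\sM}{\mathsf M}
\newcommand{\sS}{\mathsf S}
\newcommand{\sd}{\mathsf d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\artanh}{artanh}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Destruction of $abcd$ solitary waves]{Destruction of abcd Boussinesq solitary waves by a slowly varying bottom}
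\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $abcd$ systems of Bona, Chen and Saut describe long water waves travelling in both directions. In the Hamiltonian case $a,c<0$, $b=d>0$, stable solitary waves are known to survive a bottom variation of height $\ve$ and length $1/\ve$.

We consider bottoms of length $1/\ve$ whose height is of order one. We prove that the wave follows an adiabatic law, and that it is destroyed when this law drives it to a nondegenerate maximum of the momentum. Although the system is conservative, the destruction is governed by the Riccati equation of a dissipative saddle-node, with a friction coefficient produced by radiation. It takes place at a depth that differs from the critical one by an explicit multiple of $\ve^{2/3}$, given by the first zero of the Airy function. For strong surface tension we verify all the hypotheses and obtain a sharp critical depth: above it the wave is transmitted and persists for all time, and below it the wave is irreversibly destroyed.
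\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

\subsection{Setting of the problem}
We ask what becomes of a solitary wave of the $abcd$ system when it enters water of a substantially different depth. The model is
\begin{equation}\label{abcd}
\begin{cases}
(1-\partial_x^2)\partial_t\eta+\partial_x\big(a\,\partial_x^2u+(\cD(\ve x)+\eta)u\big)=0,\qquad (t,x)\in\R\times\R,\\
(1-\partial_x^2)\partial_tu+\partial_x\big(c\,\partial_x^2\eta+\eta+\frac12u^2\big)=0.
\end{cases}
\end{equation}
Here $\eta$ is the elevation, $u$ is a horizontal velocity, $\cD(\ve x)$ is the depth at rest, and $a,c<0$. For $\cD\equiv1$ this is the generic Hamiltonian system of Bona, Chen and Saut \cite{BCS1,BCS2}, normalized by $b=d=1$. The bottom was added by M.~Chen \cite{Chen}; see also \cite{Chazel}. Surface tension acts by lowering $c$ \cite{CNS}, so that $c\to-\infty$ is the limit of strong surface tension.

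According to the classical formal theory, a solitary wave on a gentle slope keeps its energy, adjusts to the local depth, and sheds its excess mass in long shelves \cite{Grimshaw,KN}. This cannot go on once the wave has the largest energy available at the local depth. For the Euler equations, computations show that the wave of maximal energy is also the one at which stability is lost \cite{Tanaka}, and that the instability can lead to breaking \cite{TDLP}. Our aim is to prove, for \eqref{abcd}, what happens to a wave that is driven to such a point.

\subsection{The Cauchy problem}
Let $U=(\eta,u)$ and $B=1-\partial_x^2$. We write $\|\cdot\|$ for the norm of $H^1\times H^1$ and $\ip\cdot\cdot$ for the $L^2$ pairing. System \eqref{abcd} is equivalent to
\begin{equation}\label{semilinear}
\partial_tU+\begin{pmatrix}0&|a|\\|c|&0\end{pmatrix}\partial_xU=-B^{-1}\partial_x\begin{pmatrix}(a+\cD(\ve x)+\eta)u\\(1+c)\eta+\frac12u^2\end{pmatrix}.
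\end{equation}
As in \cite{BCS2}, a contraction argument gives local well-posedness in $H^1\times H^1$, with persistence of regularity, and solutions continue as long as $\|U\|$ is bounded. For a constant or variable depth $D$, set
\[
H_D[U]=\frac12\int\big(|a|u_x^2+|c|\eta_x^2+\eta^2+(D+\eta)u^2\big),\qquad P[U]=\frac12\ip{JBU}{U},\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
With $H=H_{\cD(\ve x)}$, the system reads $JB\partial_tU=-\partial_xH'[U]$. The energy $H$ is conserved, and the momentum satisfies
\begin{equation}\label{dP}
\frac d{dt}P[U]=-\frac\ve2\int\cD'(\ve x)\,u^2.
\end{equation}

\subsection{Solitary waves}
A solitary wave of speed $\om$ at constant depth $D$ is an even nonzero solution $\Phi=(R,Q)\in H^1\times H^1$ of $H_D'[\Phi]=\om JB\Phi$, that is,
\begin{equation}\label{profile}
cR''+R+\tfrac12Q^2=\om BQ,\qquad aQ''+(D+R)Q=\om BR.
\end{equation}
We work in the subsonic range $\om^2<\min\{D,ac\}$. See \cite{BCL,CNS} for existence, \cite{HSS} for the spectral stability of explicit waves, and \cite{MaMu} for asymptotic stability in an integrable limit. We measure the distance from $U$ to the solitary waves of the local depth by
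\[
\dist_\ve(U)=\inf\big\{\|U-\Psi(\cdot-y)\|:\ y\in\R,\ \Psi\text{ is a solitary wave of any speed at depth }\cD(\ve y)\big\}.
\]

\subsection{Main results}\

\smallskip\noindent
{\bf Hypotheses on the bottom.} The function $\cD$ is smooth, $\inf\cD>0$, and $\cD'$ has compact support. No smallness is assumed.

\smallskip\noindent
{\bf Hypotheses on the solitary waves.} A smooth family $\Phi_{\om,D}$ of solitary waves, defined on an open set $\mathcal O$ of subsonic parameters, is \emph{admissible} if $\cL=H_D''[\Phi]-\om JB$ has kernel $\R\Phi'$ and exactly one negative eigenvalue, counted with multiplicity. These are the spectral hypotheses of \cite{DGMMP}. Define on $\mathcal O$
\[
\sE=H_D[\Phi],\qquad\sP=P[\Phi],\qquad\sI=\frac12\int Q^2,\qquad\sM=(\sM_1,\sM_2)=\int\Phi .
\]
The subscripts $\om$ and $D$ on these functions denote derivatives. The action $\sS=\sE-\om\sP$ satisfies $\sS_\om=-\sP$ and $\sS_D=\sI$. Hence
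\begin{equation}\label{thermo}
\sE_\om=\om\sP_\om,\qquad\sE_D=\sI+\om\sP_D,\qquad\sI_\om=-\sP_D.
\end{equation}
A wave is called \emph{stable} if $\sP_\om<0$, which is the Vakhitov--Kolokolov condition.

\smallskip
In the slow time $T=\ve t$, the adiabatic law is
\begin{equation}\label{ODE}
X'=\om,\qquad\sP_\om\,\om'=-\sE_D\,\cD'(X),\qquad(X,\om)(0)=(X_0,\om_0),\quad X_0\notin\supp\cD',
\end{equation}
where $D=\cD(X)$. By \eqref{thermo}, it conserves $\sE$ and gives $\frac d{dT}\sP=-\cD'(X)\sI$. We write $\Phi(T)$, $\sM(T)$, and so on, for values along the orbit. The radiation is described by the solution $w(T,Z)$ of
\begin{equation}\label{wave}
\partial_Tw+\partial_Z\big((A(X+Z)-\om)w\big)=-\sM'(T)\,\delta_{Z=0},\quad w(0)=0,\qquad A(Y)=\begin{pmatrix}0&\cD(Y)\\1&0\end{pmatrix}.
\end{equation}
Throughout, $U$ is any solution of \eqref{abcd} with
\begin{equation}\label{data}
\|U(0)-\Phi(0)(\cdot-X_0/\ve)\|\le\ve .
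\end{equation}
All statements hold for small $\ve$, uniformly over such solutions.

\begin{theorem}[Adiabatic law]\label{T1}
Suppose that the orbit \eqref{ODE} consists of stable waves of an admissible family for $0\le T\le T_0$. Then $U$ exists on $[0,T_0/\ve]$, and there is $\rho(t)=X(\ve t)/\ve+O(1)$ such that
\[
\|U(t,\cdot+\rho)-\Phi(\ve t)\|\le C\ve^{1/2},\qquad\|U(t,\cdot+\rho)-\Phi(\ve t)-\ve w(\ve t,\ve\,\cdot)\|_{L^2}\le C\ve .
\]
\end{theorem}

The speed may change sign, so total reflection is included. The order $\ve^{1/2}$ is attained whenever $w(T)\ne0$.

We say that the orbit \emph{ends at a fold} if it consists of stable waves for $0\le T<T_*<\infty$ and converges as $T\to T_*$ to $(X_*,\om_*)$, where $(\om_*,D_*)\in\mathcal O$, $D_*=\cD(X_*)$, and at this point
\begin{equation}\label{fold}
\begin{gathered}
\sP_\om=0,\qquad\kappa:=-\tfrac12\sP_{\om\om}>0,\qquad\beta:=-\sE_D\,\cD'(X_*)>0,\\
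\Gamma:=\tfrac12\big(D_*^{-1/2}(\partial_\om\sM_1)^2+D_*^{1/2}(\partial_\om\sM_2)^2\big)>0.
\end{gathered}
\end{equation}
Let $s_0=2.338\ldots$ be the first zero of $s\mapsto\Ai(-s)$, and set
\[
t_*=\frac{T_*}\ve,\qquad t_1=t_*-\ve^{-\frac13-\frac1{25}},\qquad\tau=\Big(\frac{\Gamma^2}{\kappa\beta\ve}\Big)^{1/3},\qquad f_0(s)=-\frac{\Ai'(-s)}{\Ai(-s)}.
\]
Our main result is the following.

\begin{theorem}[Destruction at a fold]\label{T2}
Suppose that the orbit \eqref{ODE} in an admissible family ends at a fold. There are $\delta_0>0$, independent of $\ve$, a time $t_\ve$ and a shift $\rho(t)$ such that $U$ exists on $[0,t_\ve]$ and the following hold.
\begin{enumerate}
\item Adiabatic regime. For $0\le t<t_1$,
\[
\|U(t,\cdot+\rho)-\Phi(\ve t)\|\le C\big(|\ve\log\ve|^{1/2}+(t_*-t)^{-1}\big).
\]
\item Critical regime. Fix $s_b<s_0$. For $t=t_*+\tau s\ge t_1$ with $s\le s_b$,
\[
\|U(t,\cdot+\rho)-\Phi_{\om(s),D_*}\|\le C(s_b)\,\ve^{\frac13+\frac1{100}},\qquad\text{where }\ \om(s)=\om_*+\frac\Gamma{\kappa\tau}f_0(s).
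\]
\item Destruction. As $\ve\to0$, $t_\ve=t_*+(s_0+o(1))\tau$ and $\rho(t_\ve)=X_*/\ve+(\om_*s_0+o(1))\tau$, and
\[
\dist_\ve(U(t_\ve))\ge\delta_0 .
\]
\end{enumerate}
\end{theorem}

In particular, a wave with $\om_*>0$ entering shallower water is destroyed at the depth
\begin{equation}\label{depth}
\cD(\ve\rho(t_\ve))=D_*-(s_0+o(1))\,\om_*\Big(\frac{\Gamma^2}{\kappa\,\sE_D}\Big)^{1/3}\,|\ve\cD'(X_*)|^{2/3}.
\end{equation}

The last theorem shows that this does occur, and it has no spectral hypothesis. For $0<F<1$ let
\begin{equation}\label{P1}
P_1(F)=2F\Big((2-F^2)\artanh\sqrt{1-F^2}-\sqrt{1-F^2}\Big),\qquad E_1(F)=-\int_F^1y\,P_1'(y)\,dy .
\end{equation}
We shall see that $P_1$ has a single critical point $F_*\approx0.35$.

\begin{theorem}[Critical depth for strong surface tension]\label{T3}
Fix $a<0$, $\om_0\in(F_*,1)$ and a compact set $\mathcal K\subset\{0<\om<\sqrt D\}$. If $|c|$ is large enough, there are an admissible family, defined on a neighborhood of $\mathcal K\cup\{(\om_0,1)\}$, and a depth $D_*\in(0,1)$ with
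\[
\lim_{c\to-\infty}D_*=\big(E_1(\om_0)/E_1(F_*)\big)^{1/2},
\]
such that the following holds. Let $\cD$ be nonincreasing from $1$ to $D_+$, and let $X_0<\inf\supp\cD'$.
\begin{enumerate}
\item Transmission. If $D_+>D_*$, there is a stable wave $\Phi_{\om_+,D_+}$ with $\sE(\om_+,D_+)=\sE(\om_0,1)$. The solution exists for all $t\ge0$, and for some $T_0$,
\[
\sup_{t\ge T_0/\ve}\ \inf_{y\in\R}\|U(t)-\Phi_{\om_+,D_+}(\cdot-y)\|\le C\ve^{1/2}.
\]
\item Destruction. If $D_+<D_*$ and $D_*$ is a regular value of $\cD$, the orbit ends at a fold at depth $D_*$, so Theorem~\ref{T2} and \eqref{depth} apply. Moreover, for each $T>T_*$ there is $\delta_1>0$, independent of $\ve$, such that for every $t\ge T/\ve$ in the lifespan of $U$,
\[
\|U(t)-\Phi_{\om,\cD(\ve y)}(\cdot-y)\|\ge\delta_1\qquad\text{whenever }(\om,\cD(\ve y))\in\mathcal K.
\]
\end{enumerate}
\end{theorem}

\subsection{Novelty and scope of the present work}
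Our starting point is the work of de Laire, Goubet, Mart\'inez Martini, Mu\~noz and Poblete \cite{DGMMP}. For the depth $1+\ve h_0(\ve t,\ve x)$, they prove that a stable wave emerges with its original speed, up to an error $O(\ve^{1/2})$. They suggest that stronger variations could destroy it.

Changes of order one are understood for generalized KdV equations, through the work of Mu\~noz \cite{Mu1,Mu2} and Holmer \cite{Holmer}. Recently, Holmer and Malik \cite{HM} treated gray Gross--Pitaevskii solitons and obtained the analogue of \eqref{wave} as a weak limit. Theorem~\ref{T1} is a counterpart of these results, with a strong error bound for the radiation. In all of these works the wave remains uniformly stable.

The threshold $\sP_\om=0$ has been studied in homogeneous media. Pelinovsky and Grimshaw \cite{PG}, and Pelinovsky, Kivshar and Afanasjev \cite{PKA}, derived formally that the shelves lead to a first order equation for the speed. The idea that radiation acts as friction at the threshold is theirs. Comech, Cuccagna and Pelinovsky \cite{CCP} proved the instability of critical generalized KdV waves. For ordinary differential equations, slow passage through a fold leads to the Airy function in the dissipative case, and to Painlev\'e~I, with the different time scale $\ve^{-1/5}$, in the conservative case \cite{Haberman}. We know of no earlier proof that topography destroys a stable solitary wave in this way, nor of an Airy delay law for a solitary wave of a conservative equation.

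Our results concern subsonic waves and bottoms that do not move. We do not decide whether the destroyed wave later blows up.

\subsection*{Idea of proof}
We first build an approximate solution from the wave, the field $w$ and a local corrector. Correctors that do not decay at infinity go back to \cite{MM,Mu1} and are used in \cite{DGMMP}. Near the fold the corrector is singular, and the energy loses its coercivity in the direction $\partial_\om\Phi$. Exactly one term of the energy estimate then has a nonintegrable coefficient, and an identity for $\sP_{\om\om}$ shows that it has the good sign. This brings us to the time $t_1$.

After $t_1$ we test the equation against a primitive of $\partial_\om\Phi$, as in the instability theory of Bona, Souganidis and Strauss \cite{BSS}. We choose the constant of integration so that the primitive sees only \emph{incoming} long waves, and we truncate it along incoming characteristics. The first step shows that these waves are negligible. For $\mu=\om-\om_*$ we obtain an integrated form of
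\[
\Gamma\dot\mu=-\kappa\mu^2-\beta\ve(t-t_*),
\]
which stays valid until $\mu$ is of order one. No decay estimate for the linearized flow is needed.

\subsection*{Organization of this paper}
Section~\ref{S2} contains preliminaries. The approximate solution is built in Section~\ref{S3} and justified in Section~\ref{S4}, which proves Theorem~\ref{T1}. Theorem~\ref{T2} is proved in Section~\ref{S5}, and Theorem~\ref{T3} in Section~\ref{S6}.

\section{Preliminaries}\label{S2}

We write $\alpha$ for small positive constants, a dot for $d/dt$, and $g_2$ for the second component of $g$. Time derivatives of functionals are computed for smooth solutions, and the resulting estimates extend by density.

\subsection{The linearized operator}
Let $\Pi=\diag(0,1)$ and $n(U)=(\frac12u^2,\eta u)$. Then
\[
\cL=\cL_0+\cL_2\partial_z^2+n'(\Phi),\qquad\cL_0=\diag(1,D)-\om J,\qquad\cL_2=\diag(c,a)+\om J.
\]
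In the subsonic range, $\cL_0$ and $-\cL_2$ are positive definite. Hence $0$ is a hyperbolic equilibrium of \eqref{profile}, and $\Phi$ decays exponentially. Also, $\cL_0+\cL_2\partial_z^2$ is coercive and its inverse has an exponentially decaying kernel. Therefore an $H^1$ solution of $\cL g=f$ decays exponentially when $f$ does. This applies to all derivatives of $\Phi$ in $(z,\om,D)$, locally uniformly in $\mathcal O$.

Let $\Lambda=\partial_\om$. The function $\Lambda\Phi$ is even, hence orthogonal to $\Phi'$, and
\begin{equation}\label{Lam}
\cL\Lambda\Phi=JB\Phi,\qquad\ip{JB\Phi}{\Lambda\Phi}=\sP_\om .
\end{equation}
A second differentiation gives $\cL\Lambda^2\Phi=2JB\Lambda\Phi-2n(\Lambda\Phi)$ and $\sP_{\om\om}=2P[\Lambda\Phi]+\ip{JB\Phi}{\Lambda^2\Phi}$. Pairing the first identity with $\Lambda\Phi$, we find
\begin{equation}\label{Pww}
\ip{n(\Lambda\Phi)}{\Lambda\Phi}-3P[\Lambda\Phi]=-\tfrac12\sP_{\om\om}.
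\end{equation}

\subsection{Coercivity}
Far from the wave the depth may be smaller than $\om^2$, so we remove the momentum there. Fix smooth functions with $\phi_0^2+\psi_0^2=1$, $\phi_0=0$ on $[-1,1]$ and $\phi_0=1$ outside $[-2,2]$. Put $\phi(z)=\phi_0(\ve z/\delta)$ and $\psi(z)=\psi_0(\ve z/\delta)$. For $|\cD(Y)-D|\le\delta$, define
\[
\mathcal B(g)=\ip{\cL g}g+\int\big(\cD(Y+\ve z)-D\big)g_2^2+2\om P[\phi g].
\]

\begin{lemma}\label{coer}
Let $(\om,D)$ range over a compact subset of $\mathcal O$ on which $\sP_\om\le0$. There are $\alpha,C>0$ such that, if $\delta$ and then $\ve$ are small,
\[
\mathcal B(g)\ge\alpha\|g\|^2-C\big(\ip g{\Phi'}^2+\ip g{JB\Phi}^2+\ip g{\Lambda\Phi}^2\big).
\]
If $\sP_\om<0$ on the compact set, the last term can be omitted.
\end{lemma}

\begin{proof}
We first treat $\ip{\cL g}g$, following Weinstein \cite{Weinstein}. Split $g\perp\Phi'$ along the negative and positive spectral subspaces, so that $\ip{\cL g}g=-g_0^2+|g_+|^2$, with $g_0\in\R$ and $|g_+|^2=\ip{\cL g_+}{g_+}$. Let $(l_0,l_+)$ be the components of $\Lambda\Phi\neq0$. By \eqref{Lam}, $|l_+|\le|l_0|\ne0$. If $g\perp JB\Phi$, then $g_0l_0=\ip{\cL g_+}{l_+}$, so $|g_0|\le|g_+|$. Equality with $g\ne0$ forces $\sP_\om=0$ and $g\in\R\Lambda\Phi$. Thus the form is positive on the orthogonal complement of the listed directions. It is a compact perturbation of a coercive form, so it is coercive there. This gives the inequality for $\ip{\cL g}g$, uniformly by compactness.

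Next let $\mathcal B_1(g)=\mathcal B(g)-2\om P[\phi g]$. As $\ve\to0$, $\mathcal B_1(g)=\mathcal B_1(\psi g)+\mathcal B_1(\phi g)+o(1)\|g\|^2$. The first term is $\ip{\cL\psi g}{\psi g}+O(\delta)\|g\|^2$. Up to an exponentially small error, $\mathcal B_1(\phi g)+2\om P[\phi g]$ is twice the quadratic part of the energy of $\phi g$, which is coercive because $\inf\cD>0$. Finally, replacing $\psi g$ by $g$ changes the three inner products by $o(1)\|g\|$.
\end{proof}

\subsection{Momentum away from the wave}

\begin{lemma}\label{far}
Let $\mathcal A(t,z)$ be a symmetric matrix. Suppose that $\|v\|+|\om(t)|+|\theta(t)|+|\mathcal A|\lesssim1$ and
\[
\partial_tv=-JB^{-1}\partial_z\big(\cL_2\partial_z^2v+\mathcal Av+n(v)\big)+\theta\partial_zv+\Sigma .
\]
Then
\[
\frac d{dt}P[\phi v]=-\frac12\int\phi^2(\partial_z\mathcal A)v\cdot v+\ip{JB\phi v}{\phi\Sigma}+O(\ve\|v\|^2).
\]
\end{lemma}

\begin{proof}
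The derivative equals $\ip{JB\phi v}{\phi\partial_tv}$. The first term of the equation contributes
\[
\ip{\partial_zB^{-1}\phi B\phi v}{\cL_2\partial_z^2v+\mathcal Av+n(v)}.
\]
The commutator $[\phi,B]$ is $O(\ve)$ from $H^1$ to $L^2$, so we may replace $B^{-1}\phi B\phi v$ by $\phi^2v$. Now integrate by parts, using that $\cL_2$ and $\mathcal A$ are symmetric and $n$ is a gradient. Every term except the one with $\partial_z\mathcal A$ contains a derivative of $\phi$, and is $O(\ve\|v\|^2)$. The transport term contributes $-\theta\ip{JB\phi v}{\phi'v}=O(\ve\|v\|^2)$.
\end{proof}

\subsection{Dynamical system}
To treat the first two theorems together, set $\sigma=1/50$ and use the following convention. In the setting of Theorem~\ref{T1}, let $\la\equiv1$ and $T_1=T_0$. In the setting of Theorem~\ref{T2}, let
\[
\la(T)=\sqrt{T_*-T},\qquad T_1=\ve t_1,\qquad\la_1=\la(T_1)=\ve^{1/3-\sigma}.
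\]
In both cases $\la$ is nonincreasing and, for $0\le T\le T_1$ and $j\ge1$,
\begin{equation}\label{orbit}
\ve\le\ve^{3\sigma}\la^3,\qquad-\sP_\om\sim\la,\qquad|\partial_T^j\om|+|\partial_T^j\sM|\lesssim\la^{1-2j}.
\end{equation}
Indeed, near a fold we have $\om'<0$, and we can use $\om$ as the independent variable. The system $dT/d\om=-\sP_\om/(\sE_D\cD')$, $dX/d\om=\om\,dT/d\om$ is smooth at $(X_*,\om_*)$. There $dT/d\om=0$ and $d^2T/d\om^2=-2\kappa/\beta$. So $\om$ and $X$ are smooth functions of $\la$, which gives \eqref{orbit}, and
\begin{equation}\label{expand}
\om=\om_*+\sqrt{\beta/\kappa}\,\la+O(\la^2),\quad X=X_*-\om_*\la^2+O(\la^3),\quad\sP=\sP_*+\cD'(X_*)\sI_*\la^2+O(\la^3).
\end{equation}
Here and below a star denotes the value at the fold.

\section{Construction of the approximate solution}\label{S3}

\subsection{The radiation field}
The matrix $A$ has eigenvalues $\pm\sqrt\cD$ and eigenvectors $r_\pm=(\pm\sqrt\cD,1)$, with
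\begin{equation}\label{eig}
Jr_\pm\cdot r_\pm=\pm2\sqrt\cD,\qquad Jr_+\cdot r_-=0.
\end{equation}
Write $w=w_+r_++w_-r_-$, with $r_\pm$ evaluated at $X+Z$. Derivatives of $w$ are taken separately on $Z>0$ and $Z<0$, and $[\,\cdot\,]$ denotes the jump at $Z=0$.

\begin{lemma}\label{lemw}
For $0\le T\le T_1$,
\[
\|w\|_{L^\infty}\lesssim\la^{-1},\quad\|w\|_{L^2}^2\lesssim1+|\log\la|,\quad\|\nabla_{T,Z}w\|_{L^2}\lesssim\la^{-2},\quad\|\nabla_{T,Z}\partial_Zw\|_{L^2}\lesssim\la^{-4},
\]
and hence $\|\nabla_{T,Z}w\|_{L^\infty}\lesssim\la^{-3}$. The incoming components are bounded:
\begin{equation}\label{incoming}
|w_-|\lesssim1\ \text{ for }Z>0,\qquad|w_+|\lesssim1\ \text{ for }Z<0.
\end{equation}
\end{lemma}

\begin{proof}
The functions $w_\pm$ solve transport equations with speeds $\pm\sqrt\cD-\om$, coupled by bounded smooth terms of order zero. The source prescribes the jump
\begin{equation}\label{jump}
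(A(X)-\om)[w]=-\sM'(T).
\end{equation}
Since the wave is subsonic, the $+$ characteristics cross $Z=0$ only from left to right, and the $-$ characteristics only from right to left. The source vanishes for small $T$. So the method of characteristics gives a unique solution, compactly supported and smooth on each side of $Z=0$.

Each characteristic picks up at most one jump. Therefore $\|w(T)\|_{L^\infty}\lesssim\la^{-1}+\int_0^T\|w\|_{L^\infty}$, and the first bound follows from Gronwall's lemma. An incoming characteristic has not yet met $Z=0$, so the components in \eqref{incoming} are $\lesssim\int_0^T\la^{-1}\lesssim1$.

The equation expresses $[\partial_Z^{j+1}w]$ through $\frac d{dT}[\partial_Z^jw]$ and jumps of lower order. By \eqref{jump} and \eqref{orbit}, $|[\partial_Z^jw]|\lesssim\la^{-1-2j}$. Now perform the $L^2$ estimate for $g=\partial_Z^jw_+$, with weight $2$ on $Z<0$ and weight $1$ on $Z>0$. The boundary term is
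\[
(\sqrt{D}-\om)\big(g(0^+)^2-2g(0^-)^2\big)\le C[g]^2.
\]
For $w_-$ we exchange the weights. Gronwall's lemma gives $\|\partial_Z^jw\|_{L^2}^2\lesssim\int_0^T\la^{-2-4j}$ for $j=0,1,2$. The time derivatives are then estimated from the equation.
\end{proof}

\subsection{Correction term}
Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Let $w^l$ be the smooth extension of $w|_{Z<0}$ by a fixed linear operator that is bounded on $L^\infty$ and on every $H^j$. Set
\[
w^{\rm far}(T,z)=\chi(z)w(T,\ve z)+(1-\chi(z))w^l(T,\ve z),\qquad\bar w=\chi\,w(T,0^+)+(1-\chi)\,w(T,0^-),
\]
and
\[
h=\cL_0w(T,0^-)-JB\int_{-\infty}^z\partial_T\Phi-\cL\bar w-\cD'(X)\,z\Pi\Phi .
\]
Since $\cL_0=J(A(X)-\om)$, the jump relation \eqref{jump} shows that $h$ decays exponentially at both ends. More precisely, $\la|h|+\la^3|\partial_Th|\lesssim e^{-\alpha|z|}$. By \eqref{ODE},
\[
\ip h{\Phi'}=\frac d{dT}\sP+\cD'(X)\sI=0.
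\]
Hence there is a unique $w^{\rm loc}\perp\Phi'$ with $\cL w^{\rm loc}=h$. The kernel hypothesis holds at the fold too, so
\[
\|w^{\rm loc}\|_{H^2}+\|zw^{\rm loc}\|_{L^2}\lesssim\la^{-1},\qquad\|\partial_Tw^{\rm loc}\|_{H^2}\lesssim\la^{-3}.
\]
The approximate solution is
\[
V(t,z)=\Phi+W,\qquad W=\ve(w^{\rm far}+w^{\rm loc}),\qquad T=\ve t.
\]
Lemma~\ref{lemw} and the inequality $\ve\le\la^3$ give
\begin{equation}\label{W}
\|W\|_{L^\infty}+\|\partial_zW\|\lesssim\frac\ve\la,\qquad\|W\|^2\lesssim\ve(1+|\log\la|),\qquad\|\partial_tV-\dot\om\Lambda\Phi\|\lesssim\frac\ve{\la^{1/2}},
\end{equation}
where $|\dot\om|\lesssim\ve/\la$.

\subsection{Error estimates}
Let $D^0(t,z)=\cD(X+\ve z)$ and $S=H_{D^0}-\om P$.

\begin{lemma}\label{lemR}
The residual $\mathcal R=JB\partial_tV+\partial_zS'[V]$ satisfies $\|\mathcal R\|_{H^{-1}}\lesssim\ve^2\la^{-3}$.
\end{lemma}

\begin{proof}
We have $S'[V]=\cL W+n(W)+(D^0-D)\Pi V$. By construction,
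\[
\partial_z\big(\cL(\bar w+w^{\rm loc})+\cD'(X)z\Pi\Phi\big)=-JB\partial_T\Phi .
\]
With $\tilde w=w^{\rm far}-\bar w$, it follows that $\mathcal R=\mathcal R_1+\mathcal R_2$, where
\begin{align*}
\mathcal R_1&=\ve J\partial_tw^{\rm far}+\ve\partial_z\big(\cL_0\tilde w+(D^0-D)\Pi w^{\rm far}\big),\\
\mathcal R_2&=\ve JB\partial_tw^{\rm loc}+\partial_zn(W)+\ve\partial_z\big(-J\partial_z\partial_tw^{\rm far}+\cL_2\partial_z^2\tilde w+n'(\Phi)\tilde w\big)\\
&\quad+\partial_z\big((D^0-D-\ve\cD'(X)z)\Pi\Phi+\ve(D^0-D)\Pi w^{\rm loc}\big).
\end{align*}
By Lemma~\ref{lemw},
\[
|\tilde w|\lesssim\ve\la^{-3}|z|,\qquad\|\partial_z^2\tilde w\|_{L^2}+\|\partial_z\partial_tw^{\rm far}\|_{L^2}\lesssim\ve\la^{-3}+\ve^{3/2}\la^{-4}\lesssim\ve\la^{-3}.
\]
Also $\|\partial_zn(W)\|_{L^2}\lesssim\ve^2\la^{-2}$ by \eqref{W}. These bounds, those on $w^{\rm loc}$, and Taylor's formula for $D^0$ control $\mathcal R_2$. Outside $[0,1]$ the function $\bar w$ is locally constant, so $\mathcal R_1=0$ there by \eqref{wave}. On $[0,1]$ we have $|\mathcal R_1|\lesssim\ve^2\la^{-3}$.
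\end{proof}

\section{Stability estimates}\label{S4}

\begin{proposition}\label{outer}
For $0\le\ve t\le T_1$ the solution exists, and $U(t,\cdot+\rho)=V+\nu\Lambda\Phi+v^\perp$ with
\[
\|v^\perp\|\lesssim\ve\la^{-3/2},\qquad|\nu|\lesssim\ve\la^{-2},\qquad|\ve\rho-X|+|P[U]-\sP|\lesssim\ve(1+|\log\la|).
\]
\end{proposition}

Together with \eqref{W} and the definition of $W$, this implies Theorem~\ref{T1} and part (1) of Theorem~\ref{T2}.

\subsection{Modulation}
As long as $U(t)$ is close to a translate of $V(t)$, the implicit function theorem gives a $C^1$ shift $\rho$ with
\[
\tilde U:=U(t,\cdot+\rho)=V+v,\qquad\ip v{\Phi'}=0.
\]
Write $v=\nu\Lambda\Phi+v^\perp$ with $v^\perp\perp\Lambda\Phi$, and set
\begin{gather*}
\theta=\dot\rho-\om,\qquad\xi=\ve\rho-X,\qquad\sd=|\xi|+|P[U]-\sP|,\\
\mathcal N^2=\|v^\perp\|^2+\la\nu^2,\qquad\cY=\mathcal N+\la^{-1/2}\sd+\ve\la^{-3/2}.
\end{gather*}
Since $W(0)=0$, we have $\cY(0)\lesssim\ve$. We work on the largest interval on which
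\begin{equation}\label{boot1}
\cY\le\ve^\sigma\la^{3/2},\qquad\text{and hence}\qquad\|v\|\lesssim\la^{-1/2}\mathcal N\le\ve^\sigma\la .
\end{equation}
Let $\hat D=\cD(\ve(\rho+z))-D^0$. Then $|\hat D|\lesssim|\xi|$, $|\partial_z\hat D|\lesssim\ve|\xi|$ and $|\partial_t\hat D|\lesssim\ve(|\theta|+|\xi|)$. The equation for $v$ is
\begin{equation}\label{eqv}
JB\partial_tv=-\partial_zG+\theta JB\partial_z\tilde U-\mathcal R,\qquad G=S'[\tilde U]-S'[V]+\hat D\Pi\tilde U.
\end{equation}
Explicitly, $G=\cL v+n'(W)v+n(v)+(D^0-D)\Pi v+\hat D\Pi\tilde U$.

Differentiate the relation $\ip v{\Phi'}=0$. By \eqref{Lam}, $JB^{-1}\partial_z\cL\Lambda\Phi=\Phi'$, so we obtain
\[
|\theta-\nu|\lesssim\|v^\perp\|+|\xi|+\|\mathcal R\|_{H^{-1}}+(\ve/\la+\|v\|)(\|v\|+|\theta|).
\]
Thus
\begin{equation}\label{theta}
|\theta|\lesssim\la^{-1/2}\cY,\qquad|\theta-\nu|\lesssim\cY.
\end{equation}
We have $\dot\xi=\ve\theta$. By \eqref{dP} and \eqref{W}, $|\frac d{dt}(P[U]-\sP)|\lesssim\ve(|\xi|+\ve/\la+\|v\|)$. Therefore
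\begin{equation}\label{dd}
|\dot\sd|\lesssim\ve\la^{-1/2}\cY.
\end{equation}

\subsection{Energy and momentum estimates}
Define $\mathcal F=\mathcal F_0+\om P[\phi v]$, where
\[
\mathcal F_0=S[V+v]-S[V]-\ip{S'[V]}v+\frac12\int\hat D\,(2V_2v_2+v_2^2).
\]

\begin{lemma}\label{lower}
For a suitable fixed $\delta$, we have $\mathcal F\ge\alpha\mathcal N^2-C(\la^{-1}\sd^2+\ve^2\la^{-3})$.
\end{lemma}

\begin{proof}
Take $Y=X$ in the definition of $\mathcal B$, and let $q=\ip{JB\Phi}v$. We claim that
\begin{equation}\label{aniso}
\mathcal B(v)\ge\alpha\mathcal N^2-Cq^2/\la .
\end{equation}
By \eqref{Lam}, $\ip{JB\Phi}{v^\perp}=q-\nu\sP_\om$ and
\[
\mathcal B(v)=\mathcal B(v^\perp)-\sP_\om\nu^2+2\nu q+O(\ve\|v\|^2).
\]
Lemma~\ref{coer} on the closure of the orbit gives $\mathcal B(v^\perp)\ge\alpha\|v^\perp\|^2-C(q^2+\la^2\nu^2)$. Since $-\sP_\om\sim\la$, this proves \eqref{aniso} when $\la$ is below a fixed small number. On the rest of the orbit we apply the last assertion of Lemma~\ref{coer} to $v$.

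Next, $P[U]=P[V]+q+\ip{JBW}v+P[v]$, and $P[V]=\sP+O(\ve/\la)$ by \eqref{W}. So $|q|\lesssim\sd+\ve/\la+\|v\|^2$. Finally,
\[
\mathcal F=\tfrac12\mathcal B(v)+O\big(\ve\la^{-1}\|v\|^2+\|v\|^3+|\xi|\|v\|\big).
\]
By \eqref{orbit} and \eqref{boot1}, the quantities $\ve\la^{-1}\|v\|^2$, $\|v\|^3$ and $\la^{-1}\|v\|^4$ are $o(\mathcal N^2)$. Young's inequality applied to $|\xi|\|v\|\lesssim\la^{-1/2}\sd\,\mathcal N$ ends the proof.
\end{proof}

\begin{lemma}\label{upper}
We have $\dot{\mathcal F}\le C\big(\ve\la^{-3/2}\cY^2+\ve^2\la^{-7/2}\cY\big)$.
\end{lemma}

\begin{proof}
Call a term \emph{acceptable} if its absolute value is bounded by the right-hand side. By \eqref{theta} and Lemma~\ref{lemR}, the following are acceptable:
\[
\ve\la^{-1/2}(\|v\|+|\theta|+|\xi|)^2,\qquad\ve\la^{-1}\cY(\|v\|+|\theta|+\cY),\qquad\|\mathcal R\|_{H^{-1}}(\|v\|+|\xi|).
\]
The gradient of $\mathcal F_0$ in $v$ is $G$, and $JB^{-1}\partial_z$ is skew-adjoint. By \eqref{eqv},
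\[
\dot{\mathcal F}_0=\theta\ip G{\partial_z\tilde U}-\ip G{JB^{-1}\mathcal R}+\partial_t\mathcal F_0,
\]
where the last derivative is taken at fixed $v$. The middle term is acceptable. For the first, we use $\partial_zS'[V]=\mathcal R-JB\partial_tV$ to get
\[
\ip G{\partial_z\tilde U}=-\frac\ve2\int\cD'(\ve(\rho+z))\tilde U_2^2+\frac\ve2\int\cD'(X+\ve z)V_2^2+\ip{\mathcal R-JB\partial_tV}v .
\]
The two integrals sum to $O(\ve(|\xi|+\|v\|))$. For the last term,
\[
\partial_t\mathcal F_0=\ip{n(v)}{\partial_tV}-\dot\om P[v]+O\big(\ve(\|v\|+|\theta|+|\xi|)\|v\|+\ve\la^{-1}|\xi|\|v\|\big).
\]
By \eqref{W} we may replace $\partial_tV$ with $\dot\om\Lambda\Phi$. Up to acceptable terms, $\dot{\mathcal F}_0$ is therefore
\[
\dot\om\,\big(\ip{n(v)}{\Lambda\Phi}-P[v]-\theta\ip{JB\Lambda\Phi}v\big).
\]
By \eqref{theta}, replacing $v$ with $\nu\Lambda\Phi$ and $\theta$ with $\nu$ produces an acceptable error. By \eqref{Pww}, what remains is
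\[
-\tfrac12\dot\om\,\sP_{\om\om}\,\nu^2 .
\]
Near the fold this is nonpositive, because $\dot\om<0$ and $\sP_{\om\om}<0$. Away from the fold it is acceptable.

It remains to differentiate $\om P[\phi v]$. Since $\phi\Lambda\Phi$ is exponentially small, $\|\phi v\|\lesssim\cY$, and $\dot\om P[\phi v]$ is acceptable. We apply Lemma~\ref{far} with
\[
\mathcal A=\diag\big(1,\cD(\ve(\rho+z))\big)-\om J+n'(V),\qquad\Sigma=\theta\partial_zV-JB^{-1}\big(\partial_z(\hat D\Pi V)+\mathcal R\big).
\]
The contributions of $\Phi$ are exponentially small on $\supp\phi$. By \eqref{W}, the term with $\partial_z\mathcal A$ is $O(\ve\la^{-1}\cY^2)$, and $\|\phi\Sigma\|\lesssim\ve\la^{-1}(|\theta|+|\xi|)+\|\mathcal R\|_{H^{-1}}$. All the resulting terms are acceptable.
\end{proof}

\subsection{Proof of Proposition~\ref{outer}}
Let $\mathcal M(T)=\sup_{[0,T]}\ve^{-1}\la^{3/2}\cY$. Integrating \eqref{dd} and Lemma~\ref{upper} in the slow time gives
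\begin{equation}\label{int}
\sd\lesssim\ve+\ve\int_0^T\mathcal M\la^{-2},\qquad\mathcal F\le C\ve^2\Big(1+\int_0^T\mathcal M^2\la^{-9/2}+\mathcal M(T)\la(T)^{-3}\Big).
\end{equation}
We insert these bounds in Lemma~\ref{lower} and multiply by $\la(T)^3/\ve^2$. As $\la$ is nonincreasing,
\[
\mathcal M(T)^2\lesssim1+\mathcal M(T)+\int_0^T\mathcal M^2\la^{-3/2}+\Big(\int_0^T\mathcal M\la^{-1}\Big)^2 .
\]
By the inequalities of Young and Cauchy--Schwarz, $\mathcal M^2\lesssim1+\int_0^T\mathcal M^2\la^{-3/2}$. In the fold case $\la^{-3/2}=(T_*-T)^{-3/4}$, which is integrable. So Gronwall's lemma gives $\mathcal M\lesssim1$. By \eqref{orbit}, $\cY\lesssim\ve^{3\sigma}\la^{3/2}$. This improves \eqref{boot1}, so the estimates hold up to $T_1$. The bound on $\sd$ follows from \eqref{int}. \qed

\section{The critical regime}\label{S5}

We now prove parts (2) and (3) of Theorem~\ref{T2}. Let
\[
L=t_*-t_1=\la_1^2/\ve,\qquad\gamma=\sqrt{D_*},\qquad\Delta(t)=\ve\cD'(X_*)(t-t_*).
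\]

\subsection{Modulation}
For $t\ge t_1$ we modulate the speed and freeze the depth. From now on $\rho$, $\om$ and $v$ are defined, through the implicit function theorem near $\Phi_*$, by
\[
U(t,\cdot+\rho)=\Phi+v,\qquad\Phi=\Phi_{\om,D_*},\qquad\om=\om_*+\mu,\qquad\ip v{\Phi_*'}=\ip v{\Lambda\Phi_*}=0 .
\]
By Proposition~\ref{outer} and \eqref{expand}, a translate of $U(t_1)$ equals $\Phi_{\om(T_1)+\nu,D_*}+W+O(\ve\la_1^{-3/2})$. Since $\|W\|_{L^\infty}\lesssim\ve/\la_1$, this decomposition satisfies the new orthogonality conditions up to $O(\ve\la_1^{-3/2})$. The parameters change by at most that order, so
\begin{equation}\label{match}
\|v(t_1)-W(t_1)\|\lesssim\ve^{\frac12+\frac32\sigma},\qquad\|v(t_1)\|^2\lesssim\la_1^3,\qquad\mu(t_1)=\sqrt{\beta/\kappa}\,\la_1+O(\ve^{\frac13+2\sigma}).
\end{equation}
Let $m(t)=\max\{\la_1,\sup_{[t_1,t]}|\mu|\}$. Fix a small $\mu_0>0$, and let $[t_1,t_\ve]$ be the largest interval on which
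\begin{equation}\label{boot2}
t\le t_*+L,\qquad|\mu|\le\mu_0,\qquad\|v\|\le m^{4/3},\qquad\int_{t_1}^tm^{3/2}\le m(t)^{1/4}.
\end{equation}
The implicit constants below do not depend on $\mu_0$. We shall show that this interval ends because $\mu(t_\ve)=-\mu_0$.

With $\theta=\dot\rho-\om$ and $\tilde D=\cD(\ve(\rho+z))-D_*$, the equation is
\begin{equation}\label{eqv2}
JB(\partial_tv+\dot\mu\Lambda\Phi)=-\partial_z\big(\cL v+n(v)+\tilde D\Pi(\Phi+v)\big)+\theta JB\partial_z(\Phi+v).
\end{equation}
Differentiating the orthogonality conditions first gives $|\dot\rho|\lesssim1$. Hence $|\tilde D|\lesssim\la_1^2+\ve|z|$, and the same computation then gives
\begin{equation}\label{mod2}
|\dot\mu|+|\theta|\lesssim\|v\|+\la_1^2 .
\end{equation}
In particular $\dot\rho=\om_*+O(m)$, so $|\dot\rho|\le\gamma-\alpha$. By \eqref{dP}, $\frac d{dt}P[U]=-\ve\cD'(X_*)\sI_*+O(\ve m)$. We integrate from $t_1$, using Proposition~\ref{outer} and \eqref{expand}:
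\begin{equation}\label{rhoP}
\ve\rho-X_*=\ve\om_*(t-t_*)+O\Big(\la_1^3+\ve\int_{t_1}^tm\Big),\qquad P[U]=\sP_*-\sI_*\Delta+O(\la_1^2m).
\end{equation}
Since $\ve\le m^3$ and $\ve L\le m^2$, it follows that
\begin{equation}\label{Dt}
\tilde D=\om_*\Delta+O\big(m^3(1+z^2)\big),\qquad|\Delta|\lesssim\la_1^2\le m^2 .
\end{equation}

\subsection{Energy and momentum estimates}

\begin{lemma}\label{energy2}
On $[t_1,t_\ve]$ we have $\|v\|+|\dot\mu|+|\theta|\lesssim m^{3/2}$, and
\begin{equation}\label{q}
q:=\ip{JB\Phi}v=\kappa\mu^2-\sI_*\Delta+O(m^3).
\end{equation}
\end{lemma}

\begin{proof}
We have $q=P[U]-\sP(\om,D_*)-P[v]$. By \eqref{rhoP}, this gives \eqref{q} with an extra error $O(\|v\|^2)$. In particular $q=O(m^2)$.

Both \eqref{abcd} and \eqref{ODE} conserve energy, so $H[U]=\sE_*+O(\ve)$. Hence
\[
H[U]-\om P[U]=\sS_*-\mu\sP_*+\om_*\sI_*\Delta+O(m^3)=\sS(\om,D_*)+\om_*\sI_*\Delta+O(m^3).
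\]
On the other hand, expanding around $\Phi$ and using \eqref{Dt},
\[
H[U]-\om P[U]=\sS(\om,D_*)+\om_*\sI_*\Delta+\frac12\ip{\cL v}v+\frac12\int\tilde Dv_2^2+O(m^3).
\]
Now apply Lemma~\ref{far} to \eqref{eqv2}. On $\supp\phi$ the source is exponentially small and $\partial_z\mathcal A=O(\ve)$. By \eqref{match}, $|P[\phi v]|\lesssim\la_1^3+\ve Lm^{8/3}\lesssim m^3$. Altogether $\mathcal B(v)=O(m^3)$, with $Y=\ve\rho$.

The form $\mathcal B$ and the direction $JB\Phi$ differ by $O(\mu_0)$ from those at the fold. So Lemma~\ref{coer} at the fold gives $\|v\|^2\lesssim m^3+q^2\lesssim m^3$. With \eqref{mod2}, the lemma follows.
\end{proof}

For small $\mu_0$, this improves the third condition in \eqref{boot2}.

\subsection{The Riccati equation}

\begin{proposition}\label{riccati}
For every $t_2\in[t_1,t_\ve]$,
\[
\Gamma\big(\mu(t_2)-\mu(t_1)\big)+\int_{t_1}^{t_2}\big(\kappa\mu^2+\beta\ve(t-t_*)\big)dt=O\big(\ve^{\frac13+\frac\sigma2}+m(t_2)^{5/4}\big).
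\]
\end{proposition}

\begin{proof}
{\bf Step 1: the test function.} Let $A_*=A(X_*)$ and $r_\pm^*=(\pm\gamma,1)$. Write $\int\Lambda\Phi_*=k_+r_+^*+k_-r_-^*$, so that $\Gamma=\gamma(k_+^2+k_-^2)$. Set
\[
\zeta_0(z)=-k_+r_+^*+\int_{-\infty}^z\Lambda\Phi_* .
\]
This function tends to $-k_+r_+^*$ at $-\infty$ and to $k_-r_-^*$ at $+\infty$. It is the sum of an odd function and the constant $\frac12(k_-r_-^*-k_+r_+^*)$. By \eqref{eig},
\begin{equation}\label{Gamma}
\ip{JB\Lambda\Phi_*}{\zeta_0}=-\Gamma .
\end{equation}
Let $\ell=m(t_2)^{-1/2}$ and $x_\pm(t)=\rho(t_2)\pm\big(\ell+\gamma(t_2-t)\big)$. With $x=z+\rho(t)$, define
\[
\zeta=\zeta_0+\zeta_1,\qquad\zeta_1(t,z)=-k_-r_-^*\,\chi\Big(\frac{x-x_+(t)}\ell\Big)+k_+r_+^*\,\chi\Big(\frac{x_-(t)-x}\ell\Big).
\]
Then $\zeta$ decays exponentially at infinity, and $\partial_t\zeta_1=(\dot\rho-A_*)\partial_z\zeta_1$. Since $|\dot\rho|\le\gamma-\alpha$, the function $\zeta_1$ vanishes for $|z|\le\ell+\alpha(t_2-t)$. Also $|z|\lesssim L$ on $\supp\partial_z\zeta_1$. From \eqref{eqv2},
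\begin{equation}\label{test}
\begin{aligned}
\frac d{dt}\ip{JBv}\zeta={}&\ip{JBv}{\partial_t\zeta}-\dot\mu\ip{JB\Lambda\Phi}\zeta\\
&+\ip{\cL v+n(v)+\tilde D\Pi(\Phi+v)-\theta JB(\Phi+v)}{\partial_z\zeta}.
\end{aligned}
\end{equation}

{\bf Step 2: the contribution of $\zeta_0$.} Here $\partial_z\zeta_0=\Lambda\Phi_*$. We use Lemma~\ref{energy2}, together with \eqref{Lam}, \eqref{Dt}, \eqref{thermo} and \eqref{Gamma}:
\begin{gather*}
\ip{\cL v}{\Lambda\Phi_*}=q+O(m^{5/2}),\qquad\ip{\tilde D\Pi\Phi}{\Lambda\Phi_*}=-\om_*\sP_D\Delta+O(m^3),\\
-\dot\mu\ip{JB\Lambda\Phi}{\zeta_0}=\Gamma\dot\mu+O(m^{5/2}).
\end{gather*}
Because $\sP_\om$ vanishes at the fold, $\theta\ip{JB\Phi}{\Lambda\Phi_*}=O(m^{5/2})$. The other terms are $O(m^3)$. By \eqref{q} and the identity $\sI_*+\om_*\sP_D=\sE_D$, the contribution of $\zeta_0$ to the right side of \eqref{test} is
\[
\Gamma\dot\mu+\kappa\mu^2+\beta\ve(t-t_*)+O(m^{5/2}).
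\]

{\bf Step 3: the contribution of $\zeta_1$.} The terms containing $\Phi$ or $\Lambda\Phi$ are $O(e^{-\alpha(\ell+t_2-t)})$. Those containing $n(v)$ or $\tilde D\Pi v$ are $O(m^3)$. For the others, note that $JA_*=\diag(1,D_*)$ and
\[
\cL_0+\cL_2\partial_z^2-\theta JB=\diag(c,a)\partial_z^2+JA_*-\dot\rho JB .
\]
By the equation for $\zeta_1$, the first derivatives of $\zeta_1$ cancel. What remains is
\[
\ip v{\diag(c+1,a+D_*)\,\partial_z^3\zeta_1}=O(\ell^{-5/2}m^{3/2}).
\]
By the last condition in \eqref{boot2}, the time integral over $[t_1,t_2]$ of all the errors in Steps 2 and 3 is $O(m(t_2)^{5/4})$.

{\bf Step 4: the boundary terms.} At $t_2$ we have $\|\zeta\|\lesssim\ell^{1/2}$, so $\ip{JBv}\zeta=O(m(t_2)^{5/4})$. At $t_1$ we have $\|\zeta\|\lesssim L^{1/2}=\ve^{-1/6-\sigma}$, so \eqref{match} gives
\[
\ip{JBv}\zeta=\ip{JBW}\zeta+O(\ve^{\frac13+\frac\sigma2}).
\]
By \eqref{W}, $\ip{JBW}\zeta=\ve\int Jw(T_1,\ve z)\cdot\zeta\,dz+O(\ve/\la_1)$. For $z>0$, up to $O(e^{-\alpha z})$, the function $\zeta$ is a bounded multiple of $r_-^*$ supported in $z\lesssim L$. In that region $r_+=r_+^*+O(\la_1^2)$. So \eqref{eig} and \eqref{incoming} give
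\[
|Jw\cdot r_-^*|\lesssim|w_-|+\la_1^2|w_+|\lesssim1 .
\]
The region $z<0$ is symmetric. Hence $|\ip{JBW}\zeta|\lesssim\ve L+\ve/\la_1\lesssim\la_1^2\le\ve^{1/3+\sigma/2}$. Integrating \eqref{test} completes the proof.
\end{proof}

\subsection{Airy law and ejection}
Put $s_1=-L/\tau$ and
\[
f(s)=\frac{\kappa\tau}\Gamma\,\mu(t_*+\tau s),\qquad g(s)=f(s_1)-\int_{s_1}^s\big(f(s')^2+s'\big)ds'.
\]
Since $\tau\sim\ve^{-1/3}$ and $\ve^{-1/3}\la_1^{5/4}\le\ve^{\sigma/2}$, Proposition~\ref{riccati} becomes
\begin{equation}\label{fg}
|f-g|\lesssim\ve^{\sigma/2}+\ve^{-1/3}\sup_{[t_1,t]}|\mu|^{5/4}.
\end{equation}
The function $f_0$ solves $f_0'=-f_0^2-s$ on $(-\infty,s_0)$ and tends to $-\infty$ at $s_0$. As $s\to-\infty$, $f_0(s)=\sqrt{-s}+O(1/|s|)$. By \eqref{match}, $f(s_1)-f_0(s_1)=O(\ve^{2\sigma})$.

{\bf Step 1: before the pole.} Fix $s_b\in(0,s_0)$ with $f_0(s_b)\le-1$. As long as $s\le s_b$ and $|f-f_0|\le1$, we have $|\mu|\lesssim\la_1$ for small $\ve$. Hence $f-g=O(\ve^{\sigma/2})$ by \eqref{fg}. Moreover,
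\[
(g-f_0)'=-(f+f_0)\big((g-f_0)+(f-g)\big).
\]
Choose $\bar s$ with $f_0\ge1$ on $(-\infty,\bar s]$. There $f+f_0>0$, so $|g-f_0|$ cannot exceed the larger of its initial value and $\sup|f-g|$. On $[\bar s,s_b]$ we use Gronwall's lemma. Thus
\[
|f-f_0|\le C(s_b)\,\ve^{\sigma/2}.
\]
In this range $\int_{t_1}^t m^{3/2}\lesssim L\la_1^{3/2}=o(\la_1^{1/4})$, because $\sigma<1/39$. So all the conditions in \eqref{boot2} hold strictly up to $s_b$. Together with Lemma~\ref{energy2}, this proves part (2) of Theorem~\ref{T2}.

{\bf Step 2: ejection.} For $s\ge s_b$ we have $g'=-f^2-s<0$, so $g\le-\frac12$ and $|g|$ increases. By \eqref{fg} and Step 1,
\[
|f-g|(s)\lesssim\ve^{\sigma/2}+\mu_0^{1/4}\sup_{[s_b,s]}|f|.
\]
For small $\mu_0$ this first gives $\sup_{[s_b,s]}|f|\le2|g(s)|$, and then $|f-g|\le|g|/2$. Hence $f<0$ and $g'\le-g^2/4$. Integration yields
\[
s-s_b\le\frac4{|g(s_b)|},\qquad\int_{s_b}^s|g|^{3/2}\le8|g(s)|^{1/2}.
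\]
The first bound improves the first condition in \eqref{boot2}. The second gives $\int_{t_1}^tm^{3/2}\lesssim L\la_1^{3/2}+m(t)^{1/2}$, which improves the last condition if $\mu_0$ is small. Therefore $\mu(t_\ve)=-\mu_0$, and
\[
s_b\le\frac{t_\ve-t_*}\tau\le s_b+\frac4{|f_0(s_b)|}+o(1).
\]
Neither $\mu_0$ nor $t_\ve$ depends on $s_b$. Letting $s_b\to s_0$ gives the asymptotics of $t_\ve$. Those of $\rho(t_\ve)$ follow from \eqref{rhoP}, since $\int m\le\la_1^{-1/2}\int m^{3/2}=o(\tau)$.

{\bf Step 3: distance to solitary waves.} Suppose that $\|U(t_\ve)-\Psi(\cdot-y)\|\le\delta_0\le\mu_0$, where $\Psi$ is a solitary wave of speed $\tilde\om$ at depth $\cD(\ve y)$. Then $\Psi(\cdot-y)$ is $O(\mu_0)$-close to $\Phi_*(\cdot-\rho)$. Both profiles are even, so $|y-\rho|\lesssim\mu_0$. Thus $\cD(\ve y)=D_*+o(1)$ and $\|\Psi-\Phi_*\|\lesssim\mu_0$, and \eqref{profile} gives $|\tilde\om-\om_*|\lesssim\mu_0$. As $\cL$ is invertible on even functions, the implicit function theorem shows that $\Psi=\Phi_{\tilde\om,\cD(\ve y)}$.

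By \eqref{rhoP}, $P[\Psi]=\sP_*+O(\delta_0)+o(1)$. Since $\kappa>0$, this forces $|\tilde\om-\om_*|\lesssim\delta_0^{1/2}$ for small $\ve$. So $U(t_\ve)$ is $O(\delta_0^{1/2})$-close to a translate of $\Phi_*$, and $|\mu(t_\ve)|\lesssim\delta_0^{1/2}$. This is impossible if $\delta_0$ is a small multiple of $\mu_0^2$. Theorem~\ref{T2} is proved. \qed

\section{End of proof of the main theorems}\label{S6}

It remains to prove Theorem~\ref{T3}.

\subsection{Solitary waves for strong surface tension}
Let $k=|c|^{-1/2}$ and $y=kx$. In this variable,
\[
k(H_D-\om P)=\int\Big(\frac12(R_y^2+R^2)+\frac12\big(|a|k^2Q_y^2+(D+R)Q^2\big)-\om(RQ+k^2R_yQ_y)\Big)dy .
\]
If $\inf(D+R)>0$, this is a coercive quadratic function of $Q$. Its minimizer is
\[
Q_k=\om\,\mathcal T^{-1}(1-k^2\partial_y^2)R,\qquad\mathcal T=D+R+ak^2\partial_y^2,
\]
and its minimum is
\[
\mathcal J_k(R)=\frac12\|R\|_{H^1}^2-\frac\om2\int\big(RQ_k+k^2R_y\,\partial_yQ_k\big)dy .
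\]
For $k=0$ we have $Q_0=\om R/(D+R)$, and $\mathcal T(Q_k-Q_0)=-k^2\partial_y^2(\om R+aQ_0)$. Pairing with $Q_k-Q_0$ gives
\[
\|Q_k-Q_0\|_{L^2}+k\|\partial_y(Q_k-Q_0)\|_{L^2}\lesssim k .
\]
Hence $\mathcal J_k-\mathcal J_0=O(k)$. By the Lax--Milgram lemma, these estimates hold uniformly on bounded sets of complex $(\om,D,R)$ with $R\in H^1$ and $\operatorname{Re}(D+R)\ge\alpha$. There $Q_k$ and $\mathcal J_k$ are holomorphic, so Cauchy's estimates give the convergence of all derivatives.

For $0<\om<\sqrt D$, the functional $\mathcal J_0$ has an even negative critical point, increasing for $y>0$ and determined by
\begin{equation}\label{EK}
R_y^2=R^2\Big(1-\frac{\om^2}{D+R}\Big),\qquad D+R(0)=\om^2 .
\end{equation}
Its Hessian is $-\partial_y^2+1-\om^2D^2(D+R)^{-3}$. This operator has positive essential spectrum and annihilates $R_y$, which has a single zero. By Sturm's theorem it has a one-dimensional kernel and one negative eigenvalue.

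On any compact set of parameters and for small $k$, the implicit function theorem gives even critical points of $\mathcal J_k$. They converge to those of $\mathcal J_0$, with all derivatives in $(\om,D)$. Their Hessians converge in norm and annihilate $R_y$. So they too have a one-dimensional kernel and one negative direction. The Hessian of $\mathcal J_k$ is the Schur complement in $\cL$ of the positive block $\mathcal T$. Hence the family $(R,Q_k)$ is admissible.

Since $k\sS=\mathcal J_k(R)$, the functions $k\sP$, $k\sE$ and $k\sI$ converge with all derivatives. So does $k\int RQ\,dx$, with the same limit as $k\sP$. Let $F=\om/\sqrt D$. By scaling and \eqref{EK},
\[
k\sP\to\om\int\frac{R^2}{D+R}\,dy=2D^{3/2}F\int_{F^2}^1\frac{(1-p)\,dp}{\sqrt{p(p-F^2)}}=D^{3/2}P_1(F).
\]
The limit of $k\sE$ is $\int R_y^2\,dy+\om D^{3/2}P_1(F)$. It is positive and vanishes as $F\to1$. By \eqref{thermo} it equals $D^2E_1(F)$.

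With $b=\sqrt{1-F^2}$, differentiation of \eqref{P1} gives
\[
P_1'(F)=2\big((3b^2-1)\artanh b-3b\big).
\]
This is negative for $b\le1/\sqrt3$. On $(1/\sqrt3,1)$, the function $\artanh b-3b/(3b^2-1)$ has positive derivative and runs from $-\infty$ to $+\infty$. So $P_1$ and $E_1$ have a single critical point $F_*$, which is a nondegenerate maximum.

\subsection{The critical depth}
In the coordinates $(F,D)$, take a rectangle $[F_1,F_2]\times[D_1,D_2]$ containing $\mathcal K$, with $0<F_1<F_*<\om_0<F_2<1$. We require its interior range of depths to contain all values of $(E_1(\om_0)/E_1(F))^{1/2}$ on $[F_1,F_2]$. Construct the family on a neighborhood of this rectangle, and let $\sE_0=\sE(\om_0,1)$.

For small $k$, $\sE$ is increasing in $D$ at fixed $F$. So the level set $\{\sE=\sE_0\}$ in the rectangle is a graph $D=\mathsf D(F)$, and $\mathsf D\to(E_1(\om_0)/E_1)^{1/2}$ smoothly. Therefore $\mathsf D$ has a single critical point, a nondegenerate minimum. We define $D_*<1$ to be the minimum value. By \eqref{thermo}, the waves to the right of the minimum are stable. At the minimum, $\sP_\om=0$, $\sP_{\om\om}<0$ and $\sE_D>0$. Along the graph $\om\,d\sP=-\sI\,dD$, so
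\begin{equation}\label{Pmax}
\sP\le\sP_*\quad\text{on }\mathcal K\cap\{\sE=\sE_0\}.
\end{equation}

To check that $\Gamma>0$, integrate \eqref{profile}:
\[
\sM_1+\sI=\om\sM_2,\qquad D\sM_2+\int RQ=\om\sM_1 .
\]
It follows that $(D-\om^2)\sM_1=-D\sI-\om\int RQ$, so $k\sM_1$ has a negative limit at the fold. If $\partial_\om\sM$ vanished there, the second identity would give $\sM_1=\partial_\om\int RQ$. But $k\,\partial_\om\int RQ$ tends to $0$ at the fold, because $P_1'(F_*)=0$. Hence $\Gamma>0$ for small $k$.

The ratio $\sE_0/\sP_*$ stays bounded as $k\to0$, so we may also assume
\begin{equation}\label{ratio}
\sE_0<\sqrt{ac}\,\sP_* .
\end{equation}
We now fix $c$. The orbit \eqref{ODE} follows the stable part of the graph, with speed bounded below. If $D_+>D_*$, it crosses $\supp\cD'$. In case (2) it reaches the depth $D_*$ in finite time with $\cD'(X_*)<0$, so it ends at a fold.

\subsection{Transmission}
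Let $D_+>D_*$. Apply Theorem~\ref{T1} with $X(T_0)>1+\sup\supp\cD'$. For $t\ge T_0/\ve$, write $U(t,\cdot+\rho)=\Phi+v$ with $\Phi=\Phi_{\om_+,D_+}$ and $v\perp\Phi'$. As long as $\|v\|$ is small, we have $\dot\rho>0$, so the overlap of $\Phi$ with the slope is exponentially small.

By \eqref{dP}, $H-\om_+P$ is nonincreasing. Since $\cD\ge D_+$ and $\|v(T_0/\ve)\|^2\lesssim\ve$, expansion around $\Phi$ gives $\ip{\cL v}v\le C(\ve+\|v\|^3)$. Conservation of $H$ gives $\om_+|\ip{JB\Phi}v|\lesssim\ve+\|v\|^2$. The coercivity of $\cL$, from the proof of Lemma~\ref{coer}, now yields $\|v\|^2\lesssim\ve+\|v\|^3$. A continuity argument proves part (1) of Theorem~\ref{T3}.

\subsection{Irreversibility}
Assume the hypotheses of part (2), and let $t\ge t_1$ be in the lifespan of $U$. We have $H[U]=\sE_0+O(\ve)$. Since $P$ is nondecreasing, Proposition~\ref{outer} gives $P[U]\ge\sP_*-o(1)$.

The inequality $H\ge\alpha\|U\|^2-\frac12\|\eta\|_{L^\infty}\|u\|_{L^2}^2$ shows that $\|U\|\lesssim1+\|u\|_{L^2}^2$. If $\|u\|_{L^2}\le1$, then
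\[
H\ge\sqrt{ac}\int\eta_xu_x+\frac12\int\eta u^2\ge\sqrt{ac}\,P-C\|u\|_{L^2}.
\]
By \eqref{ratio}, $\|u\|_{L^2}$ is therefore bounded below. Setting $\Xi(t)=\int_{t_1}^t\|u\|_{L^2}^2$, we conclude that
\begin{equation}\label{Xi}
1+\|U\|\lesssim\|u\|_{L^2}^2=\dot\Xi .
\end{equation}

Let $U^s$ be the solution with $U^s(t_1)=U(t_1)-\Phi_*(\cdot-\rho(t_1))$. This datum is $o(1)$. The energy is coercive near zero, so $U^s$ is global and remains $o(1)$. Subtract the equations \eqref{semilinear} for $U$ and $U^s$. The kernel of $B^{-1}\partial_x$ is bounded by $e^{-|x|}$, and the transport matrix is constant and diagonalizable. A weighted $L^2$ estimate and \eqref{Xi} give, for a small $\alpha$,
\[
\big\|e^{\alpha|x-\rho(t_1)|}(U-U^s)(t)\big\|_{L^2}\le C\exp\Big(C\int_{t_1}^t(1+\|U\|)\Big)\le Ce^{C\Xi(t)}.
\]

Choose $r_0>0$ such that $\cD'<0$ on $[X_*-r_0,X_*+r_0]$. Since $\ve\rho(t_1)\to X_*$, there is $\alpha_0>0$ with the following property: as long as $\ve\Xi\le\alpha_0$, the $L^2$ norm of $u$ on $\{|\ve x-X_*|\ge r_0\}$ is $o(1)$. During that time \eqref{dP} and \eqref{Xi} give $\dot P\gtrsim\ve\dot\Xi$. As $P$ is nondecreasing and $\dot\Xi\gtrsim1$, we obtain
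\[
P[U(t)]\ge\sP_*-o(1)+\alpha\min\{1,\ve(t-t_1)\}\qquad\text{for all }t\ge t_1 .
\]
Thus for $t\ge T/\ve$ with $T>T_*$, we have $P[U(t)]\ge\sP_*+\alpha_1$, where $\alpha_1>0$ does not depend on $\ve$.

Finally, suppose that $U(t)$ is within $\delta_1$ of $\Phi_{\om,\cD(\ve y)}(\cdot-y)$, with parameters in $\mathcal K$. This wave then has $\sE=\sE_0+O(\delta_1+\ve)$ and $\sP\ge\sP_*+\alpha_1-C\delta_1$. For small $\delta_1$ and $\ve$, this contradicts \eqref{Pmax} and the compactness of $\mathcal K$. The proof of Theorem~\ref{T3} is complete. \qed

\end{document}
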